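\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\ap}{\mathrm{ap}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\op}{Op}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Nonlinear Rayleigh-Taylor instability under shear]{On the nonlinear Rayleigh-Taylor instability under a monotone shear of arbitrary strength}
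\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A monotone shear removes the exponential shortwave growth from the Rayleigh-Taylor problem, and it can remove all growing modes. We prove that the instability survives in the nonlinear Euler equations. For analytic top-heavy densities and every analytic uniformly monotone shear, perturbations that are arbitrarily small in all Sobolev spaces reach a fixed size in $L^2$ while the solution stays smooth. No spectral assumption is made. If the profiles are only smooth and the density increases with height at one point, perturbations of size $\e$ reach size $\e^{o(1)}$ in $L^2$ and become arbitrarily large in $H^\sigma$, $\sigma>0$. The proof follows an algebraically growing wave up to finite amplitude, in logarithmic time and in coordinates attached to material layers.
\end{abstract}

\maketitle

\section{Introduction}
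A heavy fluid resting on a light one is unstable. This paper asks whether a horizontal shear flow can hold it up. The motion obeys the inhomogeneous Euler equations
\begin{equation}\label{e:E}
\begin{split}
\rho(u_t+u\cdot\n u)+\n p&=-g\rho\, e_2,\\
\rho_t+u\cdot\n\rho&=0,\\
\n\cdot u&=0,
\end{split}
\end{equation}
for $(x,y)\in\Omega=\T\times\R$, with $g>0$. Every pair $u_0=(U(y),0)$, $\rho_0=\rho_0(y)$ is a steady state.

For $U=0$, Hwang and Guo \cite{HG} proved nonlinear instability when $\rho_0'>0$ somewhere. Shvydkoy \cite{S} found that shear changes the linear problem drastically. For profiles whose derivatives vanish at infinity, he showed that the linearized group has essential spectral radius $e^{t\mu}$, where
\begin{equation}\label{e:mu}
\mu=\sup\big\{\sqrt{g\rho_0'(y)/\rho_0(y)}:\ U'(y)=0,\ \rho_0'(y)>0\big\},\qquad \sup\emptyset=0.
\end{equation}
Thus $\mu=0$ if $U$ has no critical points. He also showed that a weak shear leaves some unstable eigenvalues, and raised the question of nonlinear instability. Lin, Wang and Zeng \cite{LWZ} have recently constructed unstable manifolds for \eqref{e:E} under an exponential dichotomy assumption, with applications to shear flows. These nonlinear theorems, like those for a homogeneous fluid \cite{FSV,G,L}, start from exponential linear growth. They do not apply when the shear eliminates it.

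A weaker kind of growth is known to remain. For linear profiles in the Boussinesq approximation there are explicit sheared plane waves. Their density and horizontal velocity behave like $t^a$, where
\begin{equation}\label{e:a}
a(a+1)=\frac{g\rho_0'}{\rho_0U'^2};
\end{equation}
see Hartman \cite{H}, Yang and Lin \cite{YL} for stable stratification, and Zillinger \cite{Z} for unstable stratification. In the stable case, Bedrossian, Bianchini, Coti Zelati and Dolce \cite{BBCD} followed small Gevrey perturbations of Couette flow over long times. There the vorticity grows but the velocity decays. If $\rho_0'>0$, then \eqref{e:a} has a positive root. We show that this algebraic growth persists up to finite amplitude, for perturbations of finite energy in the full system \eqref{e:E}.

We prove two results, both for shears with $\inf|U'|>0$. First, suppose that the profiles are analytic and $\re\rho_0'>0$ in a complex strip, as is the case for a $\tanh$ or $\arctan$ layer. Then there are $\delta_0>0$ and smooth solutions $(u_n,\rho_n)$ on intervals $[0,T_n]$ such that
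\begin{equation}\label{e:res1}
\begin{gathered}
\|(u_n-u_0,\rho_n-\rho_0)(0)\|_{H^s}\to0\quad\text{for every }s,\\
\|u_n(T_n)-u_0\|_{L^2}\ge\delta_0,\qquad \|\rho_n(T_n)-\rho_0\|_{L^2}\ge\delta_0 .
\end{gathered}
\end{equation}
Even the horizontal average of the density changes by a fixed amount; see Theorem~\ref{t:A}. The shear may be arbitrarily strong. In particular, the theorem covers states with $\mu=0$ and no unstable eigenvalue, and Theorem~\ref{t:C} gives explicit ones. To our knowledge, this is the first proof of nonlinear Rayleigh-Taylor instability for \eqref{e:E} without a growing mode.

Second, suppose that the profiles are only smooth, and that $\rho_0'(y_0)>0$ at one point. Let $a_0$ be the positive root of \eqref{e:a} there. Theorem~\ref{t:B} gives perturbations of size $\e$ in $H^s$ which, by time $\e^{-1/a_0-o(1)}$, have size at least
\begin{equation}\label{e:res2}
\e^{-\sigma/a_0+o(1)}\quad\text{in }H^\sigma,\qquad 0\le\sigma\le1 .
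\end{equation}
So all these states are unstable in every Sobolev space of positive order. We do not know whether \eqref{e:res1} holds in this generality. We also do not treat walls or shears with $\inf|U'|=0$, such as the asymptotically flat ones of \cite{S}.

The difficulty is that a wave which reaches finite amplitude at time $T$ consists of layers thinner than $1/T$, with vorticity larger than $T$. Energy estimates lose a factor of at least $e^{cT^2}$, and such layers are exposed to secondary Kelvin-Helmholtz instability. So the usual passage from approximate to exact solutions \cite{G} is not available. We use a label of the layer, the ratio $w\approx x/t$, and $\log t$ as independent variables. In these variables the fluid moves only in the direction of $w$. The main point is that the equations linearized about the wave lose analyticity at a rate governed by its amplitude, and not by its vorticity (Lemma~\ref{l:lin}). The amplitude is integrable in $\log t$, so a Cauchy-Kovalevskaya argument covers the whole growth phase.

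Several of the tools are classical. Coordinates attached to material layers are used for long waves in \cite{Za,B}, and sheared coordinates that depend on the solution are central to \cite{BM}. Formal expansions with oscillations of finite amplitude go back to \cite{MPP}. We describe the error by a Lagrangian displacement as in \cite{FR}, and use the iteration of Nirenberg and Nishida \cite{Nir,Nis}.

\section{Sheared waves of finite amplitude}
It is convenient to transport inertia and weight separately:
\begin{equation}\label{e:G}
\rho(u_t+u\cdot\n u)+\n p=-\Theta e_2,\qquad (\p_t+u\cdot\n)(\rho,\Theta)=0,\qquad \n\cdot u=0 .
\end{equation}
The relation $\Theta=g\rho$ is preserved in time and gives \eqref{e:E}. The choice $\rho\equiv1$ gives the Boussinesq system. Let $K\ge2$, and let the steady profiles $U,\rho_0,\Theta_0$ be real on $\R$ and holomorphic in $|\im y|<1/K$, with
\begin{equation}\label{e:H}
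|U'|+|\rho_0|+|\Theta_0'|\le K\ \text{ in this strip},\qquad U',\rho_0\ge 1/K\ \text{ on }\R .
\end{equation}
In this section, $C,c>0$ depend only on $K$ and on the number of derivatives involved. Fix $r_0=r_0(K)\le1/K$ so that $B=U^{-1}$ is holomorphic in $|\im w|<2r_0$, and there
\[
|\im B|<1/(2K),\qquad |B'|\le C,\qquad \re B'\ge c,\qquad \re\rho_0(B)\ge c.
\]
The amplitude $\delta>0$ will be a small constant depending on $K$. The large parameter is an integer $L\ge1/\delta$, and we set
\begin{equation}\label{e:par}
N=L^2,\quad k=L^{100},\quad T=ke^L,\quad t=Te^\tau,\quad h=\frac1t,\quad \kappa=\frac1{kt}.
\end{equation}
The interval $-L\le\tau\le0$ corresponds to $k\le t\le T$. We write $\jb\tau=1+|\tau|$.

\subsection{Coordinates along the layers}
For a function of $\theta\in\T$, let $\bar f$ be its mean, let $\tilde f=f-\bar f$, and let $\p_\theta^{-1}f$ be the mean-free primitive of $\tilde f$. Given a pair $Z=(\zeta,q)$ of functions of $(\tau,\theta,w)$, put
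\begin{equation}\label{e:Yb}
Y=B(w)+\bar\zeta-\kappa\p_\theta^{-1}\zeta_w,\qquad b=Y+\tilde\zeta,\qquad j=b_w,
\end{equation}
and consider the change of variables
\begin{equation}\label{e:xy}
x=\theta/k+tw,\qquad y=Y(\tau,\theta,w).
\end{equation}
Since $Y_\theta=-\kappa\tilde\zeta_w$, the vector fields
\begin{equation}\label{e:X}
X_1=h\p_w,\qquad X_2=\p_w-kt\p_\theta
\end{equation}
have Cartesian components $(1,hY_w)$ and $(0,j)$. Suppose that $j\ge c$. Along each line $x=\text{const}$ we have $dy/dw=j$, so \eqref{e:xy} is a diffeomorphism of $\T\times\R$ onto the cylinder of period $2\pi/k$. The area element is $k^{-1}j\,d\theta\,dw$. We regard functions on this cylinder as functions on $\Omega$, so that $\int_\Omega f=\iint fj\,d\theta\,dw$.

Let $D=\p_\tau+q\p_w$, and define
\[
u^\ap=(w+q,\ hDY),\qquad \rho^\ap=\rho_0(b),\qquad \Theta^\ap=\Theta_0(b).
\]
Then $D_t:=\p_t+u^\ap\cdot\n=hD$, so the curves $\theta=\text{const}$ are material. Moreover,
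\[
\n\cdot u^\ap=hj^{-1}\big(j_\tau+(qj)_w\big)=hj^{-1}(Db)_w .
\]
Thus the equation $Db=0$ gives both transport equations and incompressibility.

For the momentum equation, set
\begin{align*}
P&=\rho_0(b)(Dq+q), & G&=\Theta_0(b)-\Theta_0(Y)+h^2\rho_0(b)(D^2-D)Y,\\
S&=P+GY_w, & Q&=P-G\tilde\zeta_w .
\end{align*}
Since $D_t^2=h^2(D^2-D)$, we have
\begin{equation}\label{e:force}
\rho^\ap D_tu^\ap+\Theta^\ap e_2=\big(hP,\ \Theta_0(Y)+G\big).
\end{equation}
The corresponding one-form is $\Theta_0(Y)\,dY+S\,dw+\kappa Q\,d\theta$. Choose
\[
p^\ap=-\int_0^Y\Theta_0-\int_0^w\bar S-\kappa\p_\theta^{-1}Q .
\]
The residual of the momentum equation is then
\begin{gather}
R:=\rho^\ap D_tu^\ap+\Theta^\ap e_2+\n p^\ap=\tilde E\,\n w+\kappa\bar E\,\n\theta,\label{e:R}\\
E:=\tilde S+\bar Q-\kappa\p_\theta^{-1}Q_w=P+GY_w-\overline{Gb_w}-\kappa\p_\theta^{-1}Q_w .\notag
\end{gather}
So every solution of $Db=0$, $E=0$ gives a solution of \eqref{e:G}.

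\subsection{The approximate solution}
If we put $h=\kappa=0$, these two equations become
\begin{equation}\label{e:lim}
\zeta_\tau=-qb_w,\qquad q_\tau=-q-qq_w+\frac{\overline{Gb_w}-G\,\bar b_w}{\rho_0(b)},
\end{equation}
with $b=B+\zeta$ and $G=\Theta_0(b)-\Theta_0(\bar b)$. Write the right-hand side as $\cA Z+\cF(Z)$, where $\cA$ is its linearization at $Z=0$. On mean-free functions, $\cA$ is multiplication by
\begin{equation}\label{e:A}
A(w)=\begin{pmatrix}0&-B'\\-J/B'&-1\end{pmatrix},\qquad J=\frac{\Theta_0'}{\rho_0U'^2}\circ B .
\end{equation}
On means it acts by the same matrix with $J$ replaced by $0$. The eigenvalues of $A$ are $a=-\frac12+\sqrt{\frac14+J}$ and $-1-a$, where the root has nonnegative real part. The function $\alpha=\max(0,\re a)$ is Lipschitz in $J$, and hence in $w$. From
\[
e^{sA}=e^{-s/2}\Big(\cosh\big((a+\tfrac12)s\big)+(A+\tfrac12)\int_0^s\cosh\big((a+\tfrac12)s'\big)\,ds'\Big)
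\]
we obtain
\begin{equation}\label{e:prop}
|e^{sA}|+|e^{s\cA}|\le Ce^{\alpha(w)s},\qquad s\ge0 .
\end{equation}
Also, for small $Z,Z'$,
\begin{equation}\label{e:F}
\begin{split}
|\cF(Z)-\cF(Z')|\le{}& C(|Z|+|Z'|+|Z_w|+|Z'_w|)|Z-Z'|\\
&+C(|Z|+|Z'|)|Z_w-Z'_w| .
\end{split}
\end{equation}
In these two estimates, absolute values include a supremum over $\re\theta$.

The growth rate depends on $w$, so we work with weights. Let $\omega(\tau,w)=\omega_0(w)e^{\alpha(w)\re\tau}$ with $\omega_0>0$. Let $F=(F_1,F_2)(\tau,w)$ solve $F_\tau=AF$, be holomorphic for $|\im w|<r_0$, and be real for real arguments. We call $(\omega,F)$ \emph{admissible} if $\log\omega_0$ is $K$-Lipschitz in this strip, and
\begin{gather}
|F|\le\omega\le\jb\tau^{-3}e^{-|\re w|}\qquad\text{for }-L\le\tau\le0,\ |\im w|<r_0,\label{e:adm}\\
|F_1(0,0)|,\ |F_2(0,0)|,\ |\Theta_0'(B(0))|\ \ge 1/K .\label{e:nondeg}
\end{gather}

\begin{lemma}\label{l:app}
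Let $(\omega,F)$ be admissible and let $Z^0=\delta F\cos\theta$. If $\delta$ is small and $L$ is large, there is a function $Z$, holomorphic in
\[
\cO=\{\dist(\tau,[-L,0]),\ |\im\theta|,\ |\im w|<r_0/8\}
\]
and real for real arguments, such that $Db=0$ and
\[
|Z|\le C\delta\jb\tau^{-3}e^{-|\re w|},\qquad |Z-Z^0|\le C\delta^2,\qquad |E|\le e^{-N-|\re w|}
\]
in $\cO$. At $\tau=-L$ we have $|Z-Z^0|\le e^{-N-|\re w|}$.
\end{lemma}

\begin{proof}
For $\tau\in\C$, let $\tau_*$ be the nearest point of $[-L,0]$. Define
\[
\fd=r_0-|\tau-\tau_*|-|\im\theta|-|\im w|-\frac{r_0}{8\jb{\tau_*}},\qquad
\|Z\|_{(d)}=\sup_{\fd>d}\frac{|Z|}{\omega}.
\]
Note that $\omega\le C\jb\tau^{-3}e^{-|\re w|}$ on $\{\fd>0\}$, and that $\log\omega$ has local Lipschitz constant at most $C\jb\tau$. Define $\cG$ by
\[
\big(Db,\ E/\rho_0(b)\big)=Z_\tau-\cA Z-\cF(Z)-\cG(Z).
\]
Then $\cG$ vanishes when $Z=0$, and also when $h=\kappa=0$. It involves derivatives of $Z$ of order at most four, in products of at most five factors. Otherwise it is formed by averaging, $\p_\theta^{-1}$, and composition with the profiles. By Cauchy's estimate on polydiscs of radius $cL^{-5}$, each derivative costs a factor $CL^5$. Since $|h|^2+|\kappa|\le Ck^{-2}$ and $k=L^{100}$, it follows that
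\begin{equation}\label{e:Gest}
\|\cG(Z)-\cG(Z')\|_{(d+L^{-5})}\le Ck^{-1}\|Z-Z'\|_{(d)}\quad\text{if }\|Z\|_{(d)},\|Z'\|_{(d)}\le c .
\end{equation}

Put $Z^{-1}=0$ and
\[
Z^{n+1}=Z^0+\int_{-L}^\tau e^{(\tau-s)\cA}(\cF+\cG)(Z^n)\,ds,\qquad n\ge-1 .
\]
The path runs along the real axis to $\tau_*$ and then straight to $\tau$. Along it, $\fd$ decreases at a rate of at least $c\jb s^{-2}$ per unit length, and $|e^{(\tau-s)\cA}|\,\omega(s,w)\le C\omega(\tau,w)$ by \eqref{e:prop}. The $\tau$-sections of $\{\fd>d\}$ are simply connected, so the integral is holomorphic.

Let $d_0=0$ and $d_{n+1}=d_n+r_0/(16(n+1)^2)$, so that $d_n<r_0/8$. Write $\fd_n=\fd-d_n$. We claim that for $0\le n\le N$,
\begin{equation}\label{e:ind}
|Z^n-Z^{n-1}|\le m_n\,\omega/\fd_n\quad\text{on }\{\fd_n>0\},\qquad m_n=2\delta(C_1\delta)^n,
\end{equation}
where $C_1=C_1(K)$ and $\delta$ is so small that $C_1\delta\le1/8$. The case $n=0$ follows from \eqref{e:adm}.

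Assume the claim up to $n$, and let $d_n'=(d_n+d_{n+1})/2$. Summation gives
\[
\|Z^n\|_{(d_n')}+\|Z^{n-1}\|_{(d_n')}\le C\delta\sum_{i\ge0}(i+1)^28^{-i}\le C\delta .
\]
At a point where $\fd_{n+1}>0$, apply Cauchy's estimate in $w$ with radius $\fd_{n+1}/(2\jb\tau)$. The weight changes by a bounded factor on this disc. Hence \eqref{e:F} gives
\begin{equation}\label{e:dF}
|\cF(Z^n)-\cF(Z^{n-1})|\le \frac{C\delta m_n\omega^2\jb\tau}{\fd_{n+1}^2}\le\frac{C\delta m_n\omega}{\jb\tau^2\,\fd_{n+1}^2}.
\end{equation}
Since $n\le N$, we have $d_{n+1}-d_n'\ge L^{-5}$ for large $L$. So at the same point, \eqref{e:Gest} gives
\begin{equation}\label{e:dG}
|\cG(Z^n)-\cG(Z^{n-1})|\le Ck^{-1}N^2m_n\omega .
\end{equation}
The path has length at most $L+1$, and along it $\int\jb s^{-2}\fd_{n+1}^{-2}|ds|\le C/\fd_{n+1}(\tau,\theta,w)$. As $LN^2/k\le\delta$, this proves \eqref{e:ind} for $n+1$.

Take $Z=Z^N$. It equals $Z^0$ at $\tau=-L$, and $\|Z-Z^0\|_{(r_0/8)}\le C\delta^2$. By \eqref{e:dF} and \eqref{e:dG} with $n=N$, both $Db$ and $E$ are $O(8^{-N}e^{-|\re w|})$ on $\{\fd>r_0/4\}$. On this set $b_w=B'+O(\delta)$. Finally, replace $q$ by $q-Db/b_w$, which makes $Db=0$. By Cauchy's estimate, this changes $E$ by $O(8^{-N}e^{-|\re w|})$ on $\{\fd>r_0/2\}\supset\cO$.
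\end{proof}

\subsection{Linearization about the wave}
From now on $Z$ is given by Lemma~\ref{l:app}, and $\tau\in[-L,0]$ is real. Let $(m,\eta)$ be the Fourier variables dual to $(\theta,w)$, and put
\[
\beta(\tau)=\delta\jb\tau^{-2}+N^{-1},\qquad \Lambda=N+|m|+|\eta|,\qquad \lambda=\beta\Lambda .
\]
Then
\begin{equation}\label{e:beta}
\lambda\ge1+|\eta|/k,\qquad |\beta'|\le2\beta,\qquad \int_{-L}^0\beta\,d\tau\le2\delta .
\end{equation}
Let $r_1\le r_0/16$ be a small constant depending on $K$, to be fixed in Lemma~\ref{l:lin}. For $r_1/2\le r\le r_1$, let $\cH_r$ be the space with norm $\|f\|_r=\|e^{r\Lambda}f\|_{H^2_{\theta,w}}$. Up to absolute constants, this norm equals
\begin{equation}\label{e:slice}
e^{rN}\sup_{|y_1|,|y_2|\le r}\|f(\theta+iy_1,w+iy_2)\|_{H^2}.
\end{equation}
Consequently, for $r'<r$,
\begin{equation}\label{e:alg}
\|\Lambda f\|_{r'}\le\frac{\|f\|_r}{r-r'},\qquad \|f_1f_2\|_r\le Ce^{-rN}\|f_1\|_r\|f_2\|_r .
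\end{equation}

We say that a family of operators $W(\tau)$ belongs to $\op^i$ if
\[
\|\lambda^lWf\|_r\le C\|\lambda^{l+i}f\|_r,\qquad l=0,1,2,\dots,
\]
uniformly in $\tau,r,\delta,L$. Orders add under composition. Call a function a \emph{coefficient} if it is holomorphic and uniformly bounded, with each of its derivatives in $(\tau,\theta,w)$, for $|\im\theta|,|\im w|\le r_1$. By \eqref{e:slice}, multiplication by a coefficient belongs to $\op^0$. If $f/\beta$ is a coefficient, then $f\p_w$ and $\p_w\circ f$ belong to $\op^1$. By Lemma~\ref{l:app}, this applies to $\zeta$, $q$ and their derivatives.

Let $M$ be the matrix with columns $j^{-1}X_1$, $j^{-1}X_2$, and let $\nu=(\nu_1,\nu_2)^\top$ be a Fourier multiplier, as follows:
\[
M=\begin{pmatrix}1/j&0\\hY_w/j&1\end{pmatrix},\qquad
\nu=\frac{iz}{|z|},\quad z=(\eta-ktm,\ -h\eta)^\top .
\]
The entries of $M$ are coefficients. The operator $\nu$ preserves real functions, and
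\begin{equation}\label{e:nu}
\nu^*\nu=1,\qquad X_1\nu_1+X_2\nu_2=0,\qquad \nu_1^*X_1+\nu_2^*X_2=0 .
\end{equation}
Since $\n\cdot(M\phi)=j^{-1}(X_1\phi_1+X_2\phi_2)$, every field $M\nu\psi$ is divergence-free.

Furthermore, a field $f\in L^2$ is a gradient if $\nu^*jM^\top f=0$. Indeed, the Fourier transform of $jM^\top f=(f\cdot X_1,f\cdot X_2)$ is then parallel to $(h\eta,\eta-ktm)$. This vector is bounded away from zero for $m\ne0$, and for $m=0$ we integrate in $w$. Hence $jM^\top f=(X_1\pi,X_2\pi)$ for a function $\pi$ on the cylinder, that is, $f=\n\pi$.

\begin{lemma}\label{l:nu}
We have $\p_\tau\nu\in\op^1$, $\p_\tau^2\nu\in\op^2$, and $t\nu_2,\,t\nu_2^*\in\op^1$.
\end{lemma}

\begin{proof}
Note that $|z_\tau|=|z_{\tau\tau}|\le kt|m|+h|\eta|$. If $m=0$ or $kt|m|\ge2|\eta|$, then $|z_\tau|\le3|z|$ and $|\nu_2|\le h$. Otherwise $t\le2|\eta|/k\le2\lambda$. In that case $|z_\tau|\le3|\eta|\le3t|z|\le6\lambda|z|$ and $t|\nu_2|\le2\lambda$.
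\end{proof}

The next lemma contains the main estimate. The Hessian of $p^\ap$ can be as large as $\delta kt$, but its large part is a commutator with $X_2$, which is controlled by incompressibility.

\begin{lemma}\label{l:lin}
If $r_1$ is small enough, the following statements hold.
\begin{itemize}
\item[(i)] For $\xi=M\nu\psi$,
\[
D\xi=M\nu\psi_\tau+\op^1\psi,\qquad (D^2-D)\xi=M\nu\psi_{\tau\tau}+\op^1\psi_\tau+\op^2\psi .
\]
\item[(ii)] $t^2\nu^*jM^\top(\n^2p^\ap)M\nu\in\op^2$.
\item[(iii)] The operator $\cM=\nu^*j\rho^\ap M^\top M\nu$ has an inverse in $\op^0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{l:nu}, the operator $(M\nu)_\tau+q\p_wM\nu$ is in $\op^1$, and its $\tau$-derivative is in $\op^2$. Also $q\p_w\in\op^1$. Both formulas follow.

(ii) By \eqref{e:R} and Lemma~\ref{l:app}, the residual $R$ and its derivatives are $O(T^Ce^{-N-|\re w|})$. Recall that $\log T\le2L$ for large $L$, while $N=L^2$. So \eqref{e:force} gives
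\[
-\n p^\ap=\big(hP^\sharp,\ \Theta_0(B)+G^\sharp\big),
\]
where $P^\sharp/\beta$ and $G^\sharp/\beta$ are coefficients. Let $H_{il}=-(\n^2p^\ap)(X_i,X_l)$. Differentiate the last formula along $X_i$ and take the scalar product with $X_l$. Using the symmetry of the Hessian for the mixed entry, we get
\begin{align*}
H_{11}&=h^2\big(P^\sharp_w+Y_w(\Theta_0(B)+G^\sharp)_w\big),\\
H_{21}=H_{12}&=hj\,(\Theta_0(B)+G^\sharp)_w,\\
H_{22}&=j\,\Theta_0'(B)B'+j\,X_2G^\sharp .
\end{align*}
The operator in question is $-t^2\sum\nu_i^*j^{-1}H_{il}\nu_l$. In every term except the one containing $X_2G^\sharp$, each remaining factor $t$ can be paired with $\nu_2$ or $\nu_2^*$. These terms are in $\op^2$ by Lemma~\ref{l:nu}. For the last term, \eqref{e:nu} gives
\[
t^2\nu_2^*[X_2,G^\sharp]\nu_2=-\nu_1^*(\p_w\circ G^\sharp)(t\nu_2)+(t\nu_2^*)(G^\sharp\p_w)\nu_1\in\op^2 .
\]

(iii) The matrix $j\rho^\ap M^\top M$ is uniformly positive definite for real arguments. Fix $r_1$ so that its Hermitian part remains so for $|\im\theta|,|\im w|\le r_1$. The multiplier $\nu$ commutes with complex translations. On each translate in \eqref{e:slice}, $\cM$ is therefore bounded and uniformly coercive in $L^2$, and $1-c\cM$ is a uniform strict contraction for small $c$. The Neumann series inverts $\cM$ in the norm \eqref{e:slice} with $L^2$ in place of $H^2$. Iterated commutators of $\cM$ with $\p_\theta,\p_w$ have the form $\nu^*(\text{coefficient})\nu$. This gives the bounds for all derivatives, and hence for all powers of $\Lambda$.
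\end{proof}

\subsection{The exact solution}
We use the following form of Nishida's theorem \cite{Nis}. Suppose that for all $r_1/2\le r'<r\le r_1$, the map $\Phi(s,V)$ is continuous from $[0,s_0]\times\{\|V\|_r<1\}$ to $\cH_{r'}$, and
\[
\|\Phi(s,V)-\Phi(s,V')\|_{r'}\le\frac{C\|V-V'\|_r}{r-r'},\qquad \|\Phi(s,0)\|_{r_1}\le1 .
\]
If $s_0$ is small in terms of $C$ and $r_1$, then $V_s=\Phi(s,V)$, $V(0)=0$ has a $C^1$ solution on $[0,s_0]$ with $\|V\|_{3r_1/4}<1$.

\begin{lemma}\label{l:exact}
If $\delta$ is small and $L$ is large, then \eqref{e:G} has a smooth solution on $k\le t\le T$ which coincides with $(u^\ap,\rho^\ap,\Theta^\ap)$ at $t=k$. For every $s$ it satisfies
\[
\sup_{k\le t\le T}\|(u-u^\ap,\rho-\rho^\ap,\Theta-\Theta^\ap)\|_{H^s(\Omega)}\le C_se^{-cN}.
\]
\end{lemma}

\begin{proof}
Write $\Sigma=(\rho,\Theta)$. We seek $u=u^\ap+v$ and $\Sigma=\Sigma^\ap+\Sigma_1$ in the form
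\[
\xi=M\nu\psi,\qquad v=D_t\xi-\xi\cdot\n u^\ap,\qquad \Sigma_1=(\rho_1,\Theta_1)=T^{-2}\chi-\xi\cdot\n\Sigma^\ap,
\]
with unknowns $\psi$ and $\chi=(\chi_1,\chi_2)$. The field $v=\xi_t+[u^\ap,\xi]$ is divergence-free. For any function $f$,
\[
D_t(\xi\cdot\n f)=v\cdot\n f+\xi\cdot\n D_tf .
\]
With $f=\Sigma^\ap$, this turns the transport equations into
\begin{equation}\label{e:chi}
\chi_\tau=-q\chi_w-tT^2\,v\cdot\n\Sigma_1 .
\end{equation}
With $f=u^\ap$ it gives $D_tv+v\cdot\n u^\ap=D_t^2\xi-\xi\cdot\n D_tu^\ap$. Using the derivative of \eqref{e:R} along $\xi$, the momentum equation becomes
\begin{equation}\label{e:xi}
\begin{split}
\rho D_t^2\xi+(\n^2p^\ap)\xi+\n(p-p^\ap)={}&-R+\xi\cdot\n R-T^{-2}(\chi_1D_tu^\ap+\chi_2e_2)\\
&+\rho_1\,\xi\cdot\n D_tu^\ap-\rho\,v\cdot\n v .
\end{split}
\end{equation}
It suffices to solve this equation after applying $t^2\nu^*jM^\top$, since the pressure can then be recovered.

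Set $V=(\lambda\psi,\psi_\tau,\chi)$. By Lemma~\ref{l:lin}, the projected equation reads
\begin{equation}\label{e:psi}
(\cM+\nu^*j\rho_1M^\top M\nu)\psi_{\tau\tau}=\op^1V+\mathcal N(V)-t^2\nu^*jM^\top R .
\end{equation}
Here we used that $t^2\n R$ and $t^2T^{-2}D_tu^\ap$ are coefficients. The term $\mathcal N$ comes from the last line of \eqref{e:xi} and from $\rho_1(\op^1\psi_\tau+\op^2\psi)$.

The quantities $\xi,v,\Sigma_1$ are linear in $V$, with norms in $\cH_r$ at most $T^C\|V\|_r$. Thus $\mathcal N$ and the last term of \eqref{e:chi} consist of products of two or three factors linear in $V$. At most one factor in each product loses a derivative, and all constants are bounded by $T^C$. By \eqref{e:alg}, each product gains $e^{-r_1N/2}$, and
\[
T^Ce^{-r_1N/2}\le N^{-1}\le\beta
\]
for large $L$. For the same reason, when $\|V\|_r<1$ the operator on the left of \eqref{e:psi} is invertible on $\cH_{r'}$ for $r'\le r$. Its inverse is uniformly bounded and Lipschitz in $V$.

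Together with $(\lambda\psi)_\tau=(\beta'/\beta)\lambda\psi+\lambda\psi_\tau$, equations \eqref{e:chi} and \eqref{e:psi} therefore form a system $V_\tau=\beta\,\Phi(\tau,V)$ with
\[
\|\Phi(\tau,V)-\Phi(\tau,V')\|_{r'}\le\frac{C\|V-V'\|_r}{r-r'},\qquad
\|\Phi(\tau,0)\|_{r_1}\le NT^Ce^{r_1N-N}\le1 .
\]
The map $\Phi$ is continuous, since all multipliers are strongly continuous in $\tau$ by dominated convergence. In the time variable $\int_{-L}^\tau\beta$, the interval has length at most $2\delta$ by \eqref{e:beta}. As $C$ is independent of $\delta$ and $L$, Nishida's theorem applies for small $\delta$. It gives a solution on $[-L,0]$ with $V(-L)=0$ and $\|V\|_{3r_1/4}<1$.

Every Sobolev norm of $V$ in $(\theta,w)$ is then $O(e^{-3r_1N/4})$. Passing to $(v,\Sigma_1)$ and to the variables $(x,y)$ costs only a power of $T$. Smoothness in time follows from the equations.
\end{proof}

Combining the lemmas, we obtain the main result of this section.

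\begin{theorem}\label{t:wave}
For every $K$ there are $c>0$ and $L_0$ with the following property. Suppose that \eqref{e:H} holds, $L\ge L_0$, and $(\omega,F)$ is admissible. Let
\[
F_*=\sup_{|\im w|<r_0}e^{|\re w|}|F(-L,w)| .
\]
Then \eqref{e:G} has a smooth solution on $k\le t\le T$ such that, for all integers $s\ge0$ and all $0\le\sigma\le1$,
\begin{gather}
\|(u-u_0,\rho-\rho_0,\Theta-\Theta_0)|_{t=k}\|_{H^s(\Omega)}\le C_sk^{2s+2}(F_*+e^{-N}),\label{e:in}\\
\|u(T)-u_0\|_{H^\sigma(\Omega)}\ge c(kT)^\sigma,\qquad \|\Theta(T)-\Theta_0\|_{H^\sigma(\Omega)}\ge c(kT)^\sigma .\label{e:out}
\end{gather}
The constants $C_s$ depend only on $K$ and $s$. If $\Theta_0$ is a constant multiple of $\rho_0$, then $\Theta$ is the same multiple of $\rho$.
\end{theorem}

\begin{proof}
Take the solution from Lemma~\ref{l:exact}. At $t=k$, the function $Z$ and its derivatives in $(\theta,w)$ are $O((F_*+e^{-N})e^{-|w|})$ by Lemma~\ref{l:app}. The same holds for
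\[
u_1-U(y)=w+q-U(Y),\qquad \rho_0(b)-\rho_0(Y),\qquad \Theta_0(b)-\Theta_0(Y).
\]
Each Cartesian derivative costs at most $Ck^2$. The component $u_2=hDY$ vanishes as $w\to\pm\infty$. We bound it by integrating $\p_yu_2=-\p_xu_1$ from the nearer end of a vertical line. This proves \eqref{e:in}.

At $t=T$, Lemmas~\ref{l:app} and~\ref{l:exact} give, uniformly in space,
\begin{equation}\label{e:asym}
\begin{split}
u_1-U(y)&=\delta F_2(0,w)\cos\theta+O(\delta^2),\\
\Theta-\Theta_0(y)&=\delta\,\Theta_0'(B)F_1(0,w)\cos\theta+O(\delta^2).
\end{split}
\end{equation}
Let $f$ be either left-hand side, and let $d=\pi B'(0)/(kT)$. Recall that $\p_y=j^{-1}X_2$ and $j=B'+O(\delta)$. So a vertical shift by $d$ changes $w$ by $O(1/(kT))$ and changes $\theta$ by $-\pi+O(\delta+|w|)$. By \eqref{e:nondeg} and \eqref{e:asym}, for small $\delta$ we have $|f(x,y+d)-f(x,y)|\ge c\delta$ on the set $|\theta|,|w|\le c$. The area of this set in $\Omega$ is bounded below. Hence
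\[
c\delta\le\|f(\cdot,\cdot+d)-f\|_{L^2}\le2d^\sigma\|f\|_{H^\sigma}.
\]
Fixing $\delta=\delta(K)$ gives \eqref{e:out}. The last assertion holds at $t=k$, and is preserved by transport.
\end{proof}

\section{Nonlinear instability}
We return to \eqref{e:E}. Throughout this section, $U'$ and $\rho_0$ are bounded and
\begin{equation}\label{e:mono}
\inf_\R|U'|>0,\qquad \inf_\R\rho_0>0 .
\end{equation}
After a reflection in $x$ we may assume that $U'>0$. We translate time so that the solutions of Theorem~\ref{t:wave} start at $t=0$.

\subsection{Analytic top-heavy profiles}
For a bounded increasing density, the exponent $a$ tends to zero at infinity. We compensate by choosing an envelope that decays faster than every power of $a$.

\begin{theorem}\label{t:A}
Assume \eqref{e:mono}. Suppose that $U'$ and $\rho_0$ extend to bounded holomorphic functions in a strip around $\R$, and that $\re\rho_0'>0$ there. Then there are $\delta_0>0$ and smooth solutions $(u_n,\rho_n)$ of \eqref{e:E} on intervals $[0,T_n]$ such that
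\[
\|u_n(0)-u_0\|_{H^s}+\|\rho_n(0)-\rho_0\|_{H^s}\to0\quad\text{for every }s,
\]
while
\[
\|u_n(T_n)-u_0\|_{L^2}\ge\delta_0,\qquad \|\rho_n(T_n)-\rho_0\|_{L^2}\ge\delta_0 .
\]
Moreover, there is $\phi\in C_0^\infty(\R)$, independent of $n$, such that
\begin{equation}\label{e:weak}
\int_\Omega\phi(y)\,\big(\rho_n(T_n)-\rho_0\big)\,dx\,dy\le-\delta_0 .
\end{equation}
\end{theorem}

\begin{proof}
Let $\Theta_0=g\rho_0$. Since $\rho_0'$ maps the strip into the right half-plane, the Schwarz-Pick lemma gives $|\rho_0''|\le C|\rho_0'|$ in a smaller strip. So the function $J$ in \eqref{e:A} is positive on $\R$ and has bounded logarithmic derivative in a strip. Its argument is therefore uniformly small in a thinner one. Since $a=J/(\frac12+\sqrt{\frac14+J})$, there is a strip $|\im w|<r_*$ in which $a$ is holomorphic and
\[
|a'|\le C|a|,\qquad \alpha=\re a\ge|a|/2,\qquad ce^{-C|\re w|}\le|a|\le C .
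\]
Define
\[
\omega_0=c_1|a|^3e^{-|\re w|},\qquad F=c_2\,e^{-w^2}e^{a\tau}\,(1,\,-a/B').
\]
Then $F_\tau=AF$, and $\log\omega_0$ is Lipschitz. We have $|a|^3e^{-|a||\tau|/2}\le C\jb\tau^{-3}$. So \eqref{e:adm} holds in this strip for all $\tau\le0$, if first $c_1$ and then $c_2$ are small. Now choose $K\ge1/r_*$ so large that \eqref{e:H}, \eqref{e:nondeg} and the Lipschitz bound hold. The pair $(\omega,F)$ is then admissible for every $L$. For each $l$,
\[
F_*\le C_lL^{-l}\sup_{|\im w|<r_*}e^{|\re w|}|e^{-w^2}||a|^{-l}\le C_l'L^{-l}.
\]
Since $k=L^{100}$, the right-hand side of \eqref{e:in} tends to zero as $L\to\infty$, for every $s$. The lower bounds in $L^2$ are \eqref{e:out} with $\sigma=0$.

It remains to prove \eqref{e:weak}. Let $\Psi''(y)=y\rho_0'(y)$. At time $T$,
\[
\int_{\{|w|<W\}}\big(\Psi'(b)-\Psi'(y)\big)\,dx\,dy=\int_\T\big[\Psi(b)-\Psi(Y)\big]_{w=-W}^{w=W}\,d\theta .
\]
Here we used $j=b_w$ for the first term and integrated the second in $y$. The right-hand side tends to zero as $W\to\infty$, because $b-Y$ decays exponentially. Subtracting this identity, we get
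\[
\int_\Omega y\,(\rho^\ap-\rho_0)\,dx\,dy=-\int_\Omega\int_y^b(y'-y)\rho_0'(y')\,dy'\,dx\,dy\le-c\delta^2 .
\]
Indeed, the inner integral is nonnegative everywhere, and it is at least $c\delta^2$ on $|\theta|,|w|\le c$. We also have $|\rho^\ap-\rho_0|\le Ce^{-c|y|}$ uniformly in $L$. So we may replace the weight $y$ by a fixed smooth truncation $\phi$. By Lemma~\ref{l:exact}, we may then replace $\rho^\ap$ by $\rho$.
\end{proof}

Since $\phi$ is a truncation of the height, \eqref{e:weak} expresses the release of a fixed amount of potential energy.

\subsection{Smooth profiles}
The constants in Theorem~\ref{t:wave} involve $\Theta_0'$, but not $\Theta_0$ itself. This allows us to magnify a neighborhood of a single point.

\begin{theorem}\label{t:B}
Assume \eqref{e:mono}, and let $U'',\rho_0'\in H^l(\R)$ for all $l$. Suppose that $\rho_0'(y_0)>0$, and let $a_0$ be the positive root of \eqref{e:a} at $y_0$. Fix an integer $s\ge0$ and $\gamma>0$. For all small $\e>0$ there is a smooth solution of \eqref{e:E} on an interval $[0,T_\e]$, with $T_\e\le\e^{-1/a_0-\gamma}$, such that
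\[
\|u(0)-u_0\|_{H^s}+\|\rho(0)-\rho_0\|_{H^s}\le\e
\]
and, for all $0\le\sigma\le1$,
\[
\|u(T_\e)-u_0\|_{H^\sigma}\ge\e^{\gamma-\sigma/a_0},\qquad \|\rho(T_\e)-\rho_0\|_{H^\sigma}\ge\e^{\gamma-\sigma/a_0}.
\]
\end{theorem}

\begin{proof}
Assume $y_0=0$. Let $\gamma'>0$ be small and put $\ell=1/\lceil e^{\gamma'L}\rceil$. Choose a real even function $\varphi$ whose Fourier transform lies in $C_0^\infty$ and equals $1$ near the origin. Let $U_\ell,\rho_\ell$ be the convolutions of $U,\rho_0$ with $\ell^{-1}\varphi(\cdot/\ell)$. Then $U_\ell-U$ and $\rho_\ell-\rho_0$ are $O(\ell^\infty)$ in every Sobolev space.

Consider the rescaled profiles
\[
\hat U(y)=\frac{U_\ell(\ell y)-U_\ell(0)}\ell,\qquad \hat\rho_0(y)=\rho_\ell(\ell y),\qquad \hat\Theta_0=\frac g\ell\,\hat\rho_0 .
\]
They are entire, and
\[
(\hat U',\hat\rho_0,\hat\Theta_0')(y)=\int_\R\varphi(y-y')\,(U',\rho_0,g\rho_0')(\ell y')\,dy' .
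\]
In $|\im y|\le1$ these three functions are bounded and their derivatives are $O(\ell)$. At the origin they equal $(U',\rho_0,g\rho_0')(0)+O(\ell)$. So \eqref{e:H} holds uniformly for small $\ell$. In a fixed strip, the corresponding $\alpha$ is $C\ell$-Lipschitz, and
\[
|A(w)-A_0|+|\alpha(w)-a_0|\le C\ell(1+|w|).
\]
Here $A_0$ is a constant matrix with eigenvalues $a_0$ and $-1-a_0$, and $A_0F_0=a_0F_0$ for $F_0=(1,-a_0U'(0))$. Define
\[
\omega_0=c_1e^{-2|\re w|}e^{(\alpha(w)-a_0)L},\qquad F=c_2\,e^{-w^2}e^{-a_0L}e^{(\tau+L)A(w)}F_0 .
\]
Since $\ell L\to0$, the function $\log\omega_0$ is uniformly Lipschitz. Also,
\[
\omega=c_1e^{-2|\re w|}e^{a_0\tau}e^{(\alpha-a_0)(\tau+L)}\le\jb\tau^{-3}e^{-|\re w|}
\]
for small $c_1$. By \eqref{e:prop}, $|F|\le\omega$ for small $c_2$. Duhamel's formula gives $F(0,0)=c_2F_0+O(\ell L)$. So $(\omega,F)$ is admissible, with $K$ independent of $L$, and $F_*\le Ce^{-a_0L}$.

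Let $(\hat u,\hat\rho,\hat\Theta)$ be the solution from Theorem~\ref{t:wave}. It satisfies $\hat\Theta=g\hat\rho/\ell$. Hence
\[
u=U_\ell(0)e_1+\ell\,\hat u\Big(t,\frac{x-U_\ell(0)t}\ell,\frac y\ell\Big),\qquad
\rho=\hat\rho\Big(t,\frac{x-U_\ell(0)t}\ell,\frac y\ell\Big)
\]
solve \eqref{e:E}. They are $2\pi$-periodic because $1/\ell$ is an integer. By \eqref{e:in}, the initial distance from $(u_0,\rho_0)$ in $H^s$ is at most
\[
C_s\ell^{-s}k^{2s+2}e^{-a_0L}+O(\ell^\infty)\le e^{-(a_0-(s+1)\gamma')L}
\]
for large $L$. By \eqref{e:out}, both final distances in $H^\sigma$ are at least $c\ell^{3/2}e^{\sigma L}-O(\ell^\infty)$. Let $L$ be the least integer with $e^{-(a_0-(s+1)\gamma')L}\le\e$. Then $e^L\ge\e^{-1/a_0}$. If $\gamma'$ is small in terms of $a_0,s,\gamma$, then for small $\e$ we also have $c\ell^{3/2}\ge2\e^\gamma$ and $T=L^{100}e^L\le\e^{-1/a_0-\gamma}$.
\end{proof}

\subsection{Unstable states without growing modes}
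We finish with explicit examples in which the shear removes every unstable eigenvalue.

\begin{theorem}\label{t:C}
Let $U=\Gamma y$ with $\Gamma^2\ge g$, and let $\rho_0=2+\tanh(y/3)$. Then the exponent \eqref{e:mu} vanishes, and the linearization of \eqref{e:E} has no $L^2$ eigenvalue off the imaginary axis. Nevertheless, the conclusions of Theorem~\ref{t:A} hold.
\end{theorem}

\begin{proof}
Clearly $\mu=0$, and the hypotheses of Theorem~\ref{t:A} are satisfied. Perturbations independent of $x$ have zero vertical velocity and are stationary. An eigenvalue off the imaginary axis would therefore give an integer $m\ne0$, a number $z\notin\R$, and a nonzero stream function $\phi\in H^1(\R)$ solving the Rayleigh equation (see \cite{S})
\[
-(\rho_0\phi')'+m^2\rho_0\phi+\rho_0'\Big(\frac1{y-z}+\frac g{\Gamma^2(y-z)^2}\Big)\phi=0 .
\]
After conjugation we may assume that $\im z>0$. In the strip $-3/2\le\im y\le0$ we have $|\tanh(y/3)|\le1$, so $\re\rho_0\ge1$ and $|\rho_0'|\le2/3$. The coefficients of the equation are bounded and holomorphic there, so $\phi$ extends to the strip. Gronwall's inequality on vertical segments shows that $\phi\in H^1$ on the line $\im y=-3/2$. On this line $|y-z|\ge3/2$. Multiply the equation by the conjugate of $\phi$, integrate along the line, and take the real part:
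\[
\int|\phi'|^2+m^2|\phi|^2\le\frac23\Big(\frac23+\frac49\Big)\int|\phi|^2=\frac{20}{27}\int|\phi|^2 .
\]
Hence $\phi=0$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBCD} J. Bedrossian, R. Bianchini, M. Coti Zelati, M. Dolce, \emph{Nonlinear inviscid damping and shear-buoyancy instability in the two-dimensional Boussinesq equations}, Comm. Pure Appl. Math. 76 (2023); arXiv:2103.13713.

\bibitem{BM} J. Bedrossian, N. Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. IH\'ES 122 (2015), 195--300.

\bibitem{B} Y. Brenier, \emph{Homogeneous hydrostatic flows with convex velocity profiles}, Nonlinearity 12 (1999), 495--512.

\bibitem{FSV} S. Friedlander, W. Strauss, M. Vishik, \emph{Nonlinear instability in an ideal fluid}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997), 187--209.

\bibitem{FR} E. Frieman, M. Rotenberg, \emph{On hydromagnetic stability of stationary equilibria}, Rev. Mod. Phys. 32 (1960), 898--902.

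\bibitem{G} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000), 1067--1091.

\bibitem{H} R. J. Hartman, \emph{Wave propagation in a stratified shear flow}, J. Fluid Mech. 71 (1975), 89--104.

\bibitem{HG} H. J. Hwang, Y. Guo, \emph{On the dynamical Rayleigh-Taylor instability}, Arch. Ration. Mech. Anal. 167 (2003), 235--253.

\bibitem{L} Z. Lin, \emph{Nonlinear instability of ideal plane flows}, Int. Math. Res. Not. (2004), no. 41, 2147--2178.

\bibitem{LWZ} Z. Lin, Y. Wang, C. Zeng, \emph{Unstable manifolds of stratified Euler equations}, arXiv:2608.05370.

\bibitem{MPP} D. McLaughlin, G. Papanicolaou, O. Pironneau, \emph{Convection of microstructure and related problems}, SIAM J. Appl. Math. 45 (1985), 780--797.

\bibitem{Nir} L. Nirenberg, \emph{An abstract form of the nonlinear Cauchy-Kowalewski theorem}, J. Differential Geom. 6 (1972), 561--576.

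\bibitem{Nis} T. Nishida, \emph{A note on a theorem of Nirenberg}, J. Differential Geom. 12 (1977), 629--633.

\bibitem{S} R. Shvydkoy, \emph{On the Rayleigh-Taylor instability in presence of a background shear}, J. Math. Fluid Mech. 20 (2018).

\bibitem{YL} J. Yang, Z. Lin, \emph{Linear inviscid damping for Couette flow in stratified fluid}, J. Math. Fluid Mech. 20 (2018), 445--472.

\bibitem{Za} V. E. Zakharov, \emph{Benney equations and quasiclassical approximation in the method of the inverse problem}, Funct. Anal. Appl. 14 (1980), 89--98.

\bibitem{Z} C. Zillinger, \emph{On the Boussinesq equations with non-monotone temperature profiles}, J. Nonlinear Sci. 31 (2021); arXiv:2011.02316.

\end{thebibliography}

\end{document}
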